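\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ab}{{\operatorname{ab}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ext}{{\textstyle\bigwedge}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Long finite $2$-class field towers]{Arbitrarily long finite
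$2$-class field towers of number fields of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct number fields of one fixed degree whose Hilbert $2$-class
field towers are finite and arbitrarily long. Every finite $2$-group is
the Galois group of an extension between two subfields of such a tower.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field whose $2$-class field tower is finite. By the
theorem of Golod and Shafarevich (see \cite{Roq}), the numbers of
generators and relations of the Galois group of the tower are bounded in
terms of the degree of $K$. It is natural to ask whether the degree also
bounds the length of the tower.

The classical examples are short. Lemmermeyer \cite{Lem}, for instance,
determined the towers of an infinite family of imaginary quadratic
fields with $2$-class group $(2,2,2)$, and they have length $2$.
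Quadratic fields with a $p$-class field tower of length $3$ were found
by Bush \cite{Bush} for $p=2$, and by Bush and Mayer \cite{BM} for $p=3$.
Bartholdi and Bush \cite{BB} constructed finite Schur $\sigma$-groups of
unbounded derived length; these are group-theoretic candidates for long
$3$-class field towers. If the degree is allowed to grow, then Ozaki
\cite{Oz} proved that every finite $p$-group $G$ is the Galois group of a
$p$-class field tower. Hajir, Maire and Ramakrishna \cite{HMR} bounded the
degree in terms of $\#G$, and for odd $p$ Kim \cite{Kim} obtained a bound
which is quadratic in $\log \#G$ and exponential in the length of the
Frattini series of $G$. All these bounds tend to infinity with the length
of the tower. To our knowledge there was no prime $p$ and no degree for
which finite $p$-class field towers were known to have unbounded length.

We write $K^1$ for the Hilbert $2$-class field of $K$, and put
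$K^{i+1}=(K^i)^1$, $K^\infty=\bigcup K^i$ and $G(K)=\Gal(K^\infty/K)$. The
length of a finite tower is the derived length of $G(K)$. For a pro-$2$
group $G$, the symbols $d(G)$, $r(G)$, $\Phi(G)$ and $\gamma_i(G)$ denote
the generator rank, the relation rank, the Frattini subgroup and the
terms of the lower central series. Subgroups are understood to be closed,
and a \emph{section} of $G$ is a quotient of a subgroup.

Our result is the following.

\begin{thm}\label{main}
Let $n\ge 21$, and let $\Pi$ be any finite $2$-group. Then there are
infinitely many totally complex number fields $K$ of degree $2^n$, with
$\rank\Cl_2(K)=42$, such that
\begin{enumerate}
\item[i)] the $2$-class field tower of $K$ is finite;
\item[ii)] there are fields $K\subseteq E\subseteq E'\subseteq K^\infty$
such that $E'/E$ is normal with Galois group $\Pi$.
\end{enumerate}
In particular, the finite $2$-class field towers of number fields of
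degree $2^{21}$ have unbounded length.
\end{thm}

We have not tried to make the constants $21$ and $42$ as small as
possible. The method does not reach quadratic fields, and we prove
nothing for odd $p$.

The idea is to prescribe only a bounded number of layers of the tower,
and to choose them so that they force the rest. In Section~\ref{S2} we
find biquadratic fields whose tower group $\Gamma$ is metacyclic and has
a quotient $(\Z/s)^2$, where $s$ is a large power of $2$. In
Section~\ref{S3} we show that an elementary abelian layer can be added to
a finite tower by an extension of degree $4$ of the base field. The layer
may be arbitrarily large, provided that it is defined by few relations.
In this way we obtain a tower group with a normal subgroup $N$ on $40s$
generators whose quadratic relations are those of a certain matrix group.
Section~\ref{S4} shows that these relations make $N$ finite. We have no
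control over the remaining relations, but in effect there are only
$O(s^2)$ of them, whereas the number of commutators of weight $3$ has
order $s^3$. They are therefore too few to destroy a given section $\Pi$
when $s$ is large. The parts are put together in Section~\ref{S5}.

\section{Preliminary Results on Quadratic and Biquadratic Fields}\label{S2}

Dominguez, Miller and Wong \cite{DMW} used Goldbach representations of
$4u^t$ (cf.\ Perelli \cite{Per}) to construct imaginary quadratic fields
with large cyclic $2$-class groups. We follow their idea. Since we need
congruence conditions to an arbitrary modulus, we include the application
of the circle method.

\begin{lem}\label{Lgold}
Let $t,m\ge2$ and $(a,m)=1$. Then there are a positive multiple $u$ of $m$
and primes $p\equiv a$, $p'\equiv -a \bmod m$ with $p+p'=4u^t$.
\end{lem}

\begin{proof}
Implied constants may depend on $t$ and $m$. Let $Y$ be a large integer,
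put $c=4m^t$, $X=cY^t$, $e(\alpha)=e^{2\pi i\alpha}$, and
$$ f(\alpha)=\sum_{\substack{p\le X\\ p\equiv a\ (m)}} e(\alpha p)\log p,
\quad g(\alpha)=\sum_{p\le X}e(\alpha p)\log p,\quad
h(\alpha)=\sum_{y=1}^{Y}e(\alpha cy^t).$$
It suffices to show that $\int_0^1 fg\overline h\ne0$. Put
$Q=(\log X)^\kappa$, and let $\fM$ be the union of the arcs
$|\alpha-b/q|\le Q/X$ with $q\le Q$ and $(b,q)=1$. Weyl's inequality, in
the form given in \cite[\S4]{GT}, says that $|h(\alpha)|\ge\delta Y$
implies $\|qc\alpha\|\ll\delta^{-O(1)}Y^{-t}$ for a positive integer
$q\ll\delta^{-O(1)}$. Hence we can fix $\kappa\ge6$ such that
$|h|\le Y(\log X)^{-2}$ outside $\fM$. By Parseval's identity, the
complement of $\fM$ contributes $O(XY/\log X)$.

Let $T(\beta)=\sum_{1\le j\le X}e(j\beta)$. The theorem of Siegel and
Walfisz shows (cf.\ \cite[Ch.~3]{Vau}) that at $\alpha=b/q+\beta\in\fM$ we
have, with errors smaller than $X$ divided by any power of $\log X$,
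$$ f(\alpha)\approx\frac{T(\beta)}{\varphi(m)}\,{\mathbb E}_z\,e(bz/q),
\qquad g(\alpha)\approx\frac{\mu(q)}{\varphi(q)}\,T(\beta).$$
Here ${\mathbb E}_z$ is the average over the reduced residues $z$ modulo
$\operatorname{lcm}(q,m)$ with $z\equiv a\bmod m$. Let $N=cy^t\le X$, and
let $c_q$ be Ramanujan's sum. For a prime $\ell$, the average of
$c_\ell(z-N)$ is $-1$ if $\ell\mid N$; this covers all $\ell\mid m$.
Otherwise it is $1/(\ell-1)$. Thus
${\mathbb E}_z\,c_q(z-N)=\mu(q)c_q(N)/\varphi(q)$ for squarefree $q$.
Since $\int_{|\beta|\le Q/X}T(\beta)^2e(-N\beta)\,d\beta=N+O(X/Q)$, we get
$$\int_\fM f(\alpha)g(\alpha)e(-N\alpha)\,d\alpha=\frac N{\varphi(m)}
\sum_{q\le Q}\frac{\mu(q)^2c_q(N)}{\varphi(q)^2}
+O\Big(\frac X{\log X}\Big).$$
The sum over all $q$ is the usual Goldbach singular series, which exceeds
$1$ because $N$ is even. The terms with $q>Q$ contribute at most
$$Q^{-1/2}\prod_{\ell\mid N}\Big(1+\frac{\ell^{1/2}}{\ell-1}\Big)
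\prod_\ell\Big(1+\frac{\ell^{1/2}}{(\ell-1)^2}\Big)\ll
Q^{-1/2}\sum_{j\mid y}1$$
in absolute value. Summing over $y\le Y$ we find
$\int_\fM fg\overline h\gg XY$.
\end{proof}

The next lemma is contained in \cite[\S2]{DMW}.

\begin{lem}\label{Lcl}
Let $t$ be a power of $2$, and let $p\equiv3$, $p'\equiv1\bmod4$ be primes
with $p+p'=4u^t$. Then $\Q(\sqrt{-pp'}\,)$ has an ideal class of
order $2t$.
\end{lem}

\begin{proof}
The number $x=(p-p')/2=p-2u^t$ is odd and prime to $u$. The integer
$(x+\sqrt{-pp'}\,)/2$ has norm $u^{2t}$ and is prime to its conjugate, so
it generates an ideal $\fa^{2t}$, where $\fa$ has norm $u>1$ and is prime
to its conjugate. A generator of $\fa^t$ could not be rational, and its
norm would satisfy $4u^t\ge pp'>p+p'$. This is impossible.
\end{proof}

\begin{prop}\label{Pseed}
For every power $t\ge 2$ of $2$ there is an imaginary biquadratic field
$k$ such that $G(k)$ is a finite metacyclic group with a quotient
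$(\Z/t)^2$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{Lgold} first with $m=4$ and then with $m=4p_1p_2$. We get
distinct primes $p_1\equiv p_3\equiv3$ and $p_2\equiv p_4\equiv1\bmod4$
such that $p_1+p_2$ and $p_3+p_4$ have the form $4u^t$, and
$$(p_4/p_1)=(p_4/p_2)=(p_3/p_2)=-1.$$
Since $4u^t$ is a square, we also have $(p_1/p_2)=(p_3/p_4)=+1$. Put
$k=\Q(\sqrt{-p_1p_2},\sqrt{-p_3p_4}\,)$ and $\Gamma=G(k)$. The Hilbert
$2$-class fields of $\Q(\sqrt{-p_1p_2}\,)$ and $\Q(\sqrt{-p_3p_4}\,)$ have
coprime discriminants, so Lemma~\ref{Lcl} gives the required quotient
of $\Gamma$.

The group $G=\Gal(k^\infty/\Q)$ is generated by inertia groups
$\la x_i\ra$ of order $2$, one above each $p_i$. Hence
$G^\ab=\Gal(\Q(\sqrt{p_1^*},\ldots,\sqrt{p_4^*}\,)/\Q)$, where $p_j^*$ is
the prime discriminant belonging to $p_j$. The decomposition groups are
central extensions of procyclic groups, so they are abelian. Define
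$a_{ij}\in\F_2$ by $(p_j^*/p_i)=(-1)^{a_{ij}}$, and let $c_{ij}$ be the
class of $[x_i,x_j]$ in the $\F_2$-vector space
$\gamma_2(G)/\gamma_3(G)$. As $x_i$ commutes with a Frobenius element at
$p_i$, we have $\sum_{j\ne i}a_{ij}c_{ij}=0$, that is,
$$a_{13}c_{13}+c_{14}=c_{23}+c_{24}=a_{31}c_{13}+c_{23}=c_{14}+c_{24}=0.$$
Quadratic reciprocity gives $a_{13}+a_{31}=1$, and it follows that
$c_{13}=c_{14}=c_{23}=c_{24}=0$.

In the Lie algebra $\bigoplus\gamma_i(G)/\gamma_{i+1}(G)$, the subalgebras
generated by $x_1,x_2$ and by $x_3,x_4$ therefore commute. The groups
$\la x_1,x_2\ra$ and $\la x_3,x_4\ra$ are dihedral. With $a=x_1x_2$ and
$b=x_3x_4$ we conclude that $\gamma_i(G)/\gamma_{i+1}(G)$ is spanned by
$a^{2^{i-1}}$ and $b^{2^{i-1}}$ for $i\ge2$. Consequently
$\Gamma=\la a,b\ra\gamma_2(G)=\la a,b\ra$, and
$[a,b]\in\gamma_3(G)\subseteq\la a^4,b^4\ra$.

We claim that every finite quotient $\Delta$ of $\Gamma$ is metacyclic. By
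Blackburn's criterion \cite[III.11.3]{Hup} we may factor out
$\Phi(\gamma_2(\Delta))\gamma_3(\Delta)$, and so assume that $z=[a,b]$ is
central of order $2$. Then $x\mapsto x^4$ is a homomorphism, hence
$z=g^{2^j}$ for some $g$ and some $j\ge2$. Take $j$ maximal. All elements
of $\Phi(\Delta)$ have the form $x^2$ or $x^2z$, so $g\notin\Phi(\Delta)$.
Thus $\la g\ra$ is a normal subgroup with cyclic quotient, as claimed. In
particular $k^\infty=k^2$, and $\Gamma$ is finite.
\end{proof}

\section{Enlarging a Finite Tower}\label{S3}

In this section $K$ is a totally complex field with finite $2$-class field
tower. We put $L=K^\infty$, $\Gamma=G(K)$, $d=d(\Gamma)$, $r=r(\Gamma)$
and $\Lambda=\F_2[\Gamma]$. The augmentation ideal $I$ of $\Lambda$ has $d$
generators, and free $\Lambda$-modules are injective. The largest rank of
a free direct summand of a finite $\Lambda$-module $X$ is $\dim\nu X$,
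where $\nu=\sum_{g\in\Gamma}g$.

We use the methods of Ozaki \cite{Oz} and of Hajir, Maire and Ramakrishna
\cite{HMR}. Lemmas~\ref{Lunit} and~\ref{Lstab} are essentially in
\cite{HMR}, as is the use of a base change to deal with the obstruction to
an embedding problem. A bounded cost for each Frattini layer appears, for
odd $p$, in Kim's bound \cite{Kim}. What we need in addition is a
hypothesis which involves only numbers of generators and relations, and no
group orders; this is provided by Proposition~\ref{Plift}.

\subsection{Units and Ray Class Fields}

Let $E_K$ and $E_L$ be the unit groups, and put $\cE=E_L/E_L^2$.

\begin{lem}\label{Lunit}
We have $r\le d+\frac12(K:\Q)$ and $\dim\nu\cE\ge\frac12(K:\Q)-r$.
\end{lem}

\begin{proof}
The space $E_K/E_K^2$ has dimension $\frac12(K:\Q)$, and its quotient
$E_K/E_K^2N_{L/K}E_L$ has dimension $r-d$ (see \cite{Roq}). By Kummer
theory, the kernel of $E_K/E_K^2\to\cE$ has dimension at most $d$. Both
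claims follow.
\end{proof}

Call a prime $\fq$ of $K$ \emph{admissible} if it is odd and splits
completely in $L$. The choice of a prime $\fQ\mid\fq$ of $L$ identifies
$(\OO_L/\fq)^\times\otimes\F_2$ with $\Lambda$. A finite set $S$ of
admissible primes, with such choices, thus gives a $\Lambda$-linear map
$f_S:\cE\to\Lambda^S$. Let $C_S$ be its cokernel, and let $L_S$ be the
maximal elementary abelian $2$-extension of $L$ unramified outside $S$.
Since $L$ has odd class number, class field theory gives
$\Gal(L_S/L)=C_S$, and the basis vectors of $\Lambda^S$ map to generators
of the inertia groups of the primes $\fQ$. Let $u_S\in H^2(\Gamma,C_S)$ be
the class of the group extension $\Gal(L_S/K)$.

\begin{lem}\label{Lray}\mbox{}
\begin{enumerate}
\item[i)] Every $\Lambda$-linear map $\cE\to\Lambda^j$ has the form $f_S$,
and $S$ can be chosen disjoint from any given finite set.
\item[ii)] Let $S$ and $T$ be disjoint, and let
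$\phi:\Lambda^T\to\Lambda^S$ be $\Lambda$-linear with $\phi f_T=f_S$. Then
the induced map $C_T\to C_S$ sends $u_T$ to $u_S$.
\end{enumerate}
\end{lem}

\begin{proof}
Under the identifications
$\Hom_\Lambda(\cE,\Lambda)=\Hom(\cE,\F_2)=\Gal(L(\sqrt{E_L}\,)/L)$, the map
$f_{\{\fq\}}$ corresponds to the Frobenius of $\fQ$. Chebotarev's theorem
provides infinitely many $\fQ$ of degree one with given Frobenius, and
this proves i).

The restriction maps $\pi_S:C_{S\cup T}\to C_S$ and
$\pi_T:C_{S\cup T}\to C_T$ send $u_{S\cup T}$ to $u_S$ and $u_T$. The map
$\Lambda^S\oplus\Lambda^T\to\Lambda^S$, $(x,y)\mapsto x-\phi(y)$, kills the
image of $\cE$. Hence $\pi_S-\phi\pi_T$ factors through $\Lambda^S$, and
ii) follows from $H^2(\Gamma,\Lambda^S)=0$.
\end{proof}

\subsection{Quadratic Base Change}

\begin{lem}\label{Lstab}
If $(K:\Q)\ge2(r+2d)$, then $K$ has quadratic extensions $K_1$ and $K_2$,
not contained in $L$, such that $K_1^\infty=LK_1$ and
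$G(K_2)\simeq\Gamma\times\Z/2$.
\end{lem}

\begin{proof}
By Lemma~\ref{Lunit} there are surjections
$\cE\to\Lambda^{2d}\to I\oplus I\subset\Lambda^2$. Write the composite as
$f_S$ with $S=\{\fq_1,\fq_2\}$. The quadratic extension $L_{\{\fq_1\}}/L$
is ramified above $\fq_1$, so it is not contained in $L(\sqrt{E_L}\,)$.
We may therefore choose $\fQ_2$ inert in $L_{\{\fq_1\}}$. Writing the
first surjection as $f_T$ we have $C_T=0$, so $u_S=0$ by
Lemma~\ref{Lray}. Thus $\Gal(L_S/K)\simeq\Gamma\times\F_2^2$.

Let $\Omega$ be the maximal pro-$2$ extension of $L$ which is unramified
outside $S$ and has ramification indices at most $2$. Its Galois group is
generated by inertia groups and has Frattini quotient $\Gal(L_S/L)$. A
decomposition group above $\fQ_2$ is abelian and maps onto this quotient.
Hence $\Gal(\Omega/L)$ is abelian and generated by involutions, and
$\Omega=L_S$.

The fixed field of $\Gamma\times 0$ contains a quadratic extension $K_1/K$
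ramified exactly at $\fq_1$, and a quadratic extension $K_2/K$ ramified
exactly at $S$. Both $K_i^\infty$ lie in $\Omega$, and looking at the
ramification we get $K_1^\infty=L_{\{\fq_1\}}=LK_1$ and $K_2^\infty=L_S$.
\end{proof}

\begin{lem}\label{Lemb}
Let $K_1$ be as in Lemma~\ref{Lstab}, so that $G(K_1)=\Gamma$. Let $H$ be
an extension of $\Gamma$ by a finite $\Lambda$-module $A$. Then
$\Gal(\overline\Q/K_1)\to\Gamma$ lifts to a homomorphism into $H$ which is
unramified outside a finite set of admissible primes of $K_1$.
\end{lem}

\begin{proof}
Put $X=\Spec\OO_K$ and $X_1=\Spec\OO_{K_1}$. We regard $A$ as a finite
\'etale group scheme over $X$, with Cartier dual $A^D$, and use flat
cohomology. The class of $H$ gives $\alpha\in H^2(X,A)$, with pull-back
$\alpha_1\in H^2(X_1,A)$. For open $U\subseteq X_1$ the map
$H^2(\pi_1(U),A)\to H^2(U,A)$ is injective. So it suffices to find a
finite set $T$ of admissible primes such that $\alpha_1$ vanishes on
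$U=X_1\setminus T$.

By Artin--Mazur duality (\cite[III.3]{Mil}, \cite{DH}), the cup product
$$H^2(U,A)\times H^1_c(U,A^D)\lra H^3_c(U,{\mathbb G}_m)=\Q/\Z$$
is a perfect pairing of finite groups, and restriction from $X_1$ to $U$
is dual to the natural map $H^1_c(U,A^D)\to H^1(X_1,A^D)$. The classes in
the image of this map vanish over the completions at the primes of $T$.
It is therefore enough to choose $T$ so that $\alpha_1\cup\xi_1=0$ for all
$\xi_1\in H^1(X_1,A^D)$ which vanish at these primes.

The finite group $H^1(X_1,A^D)$ injects into $H^1(K_1,A^*)$, where
$A^*=\Hom(A,\pm1)$ is a $\Gamma$-module. If a class has nonzero
restriction to $LK_1$, then by Chebotarev's theorem it is nonzero at some
admissible prime. Let $T$ contain one such prime for each such class. A
class $\xi_1$ which vanishes at $T$ then agrees, over $K_1$, with the
inflation of an element of $H^1(\Gamma,A^*)$. Let $\xi\in H^1(X,A^D)$ be
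the image of this element under the morphism $A^*\to A^D$ induced by
$\{\pm1\}\to\mu_2$. By injectivity, $\xi_1$ is the pull-back of $\xi$.
Pull-back acts on $H^3(\,\cdot\,,{\mathbb G}_m)=\Q/\Z$ as multiplication
by the degree, so $\alpha_1\cup\xi_1=2(\alpha\cup\xi)=0$.
\end{proof}

\subsection{Adding a Layer}

\begin{prop}\label{Plift}
Write $\Gamma=F/R$, where $F$ is a free pro-$2$ group of rank $d$, and let
$\rho_1,\ldots,\rho_m\in R$. Let $H$ be the quotient of $F/\Phi(R)$ by the
normal closure of the $\rho_i$, and let $A$ be the image of $R$ in $H$. If
$$(K:\Q)\ge2(r+2d+m),$$
then there are an extension $K'/K$ of degree $4$ and an epimorphism
$G(K')\to H$ whose kernel is the commutator subgroup of the inverse image
of $A$.
\end{prop}

\begin{proof}
Take $K_1$ as in Lemma~\ref{Lstab}. In this proof the symbols $L$, $\cE$,
$f_S$, $C_S$ and $u_S$ refer to $K_1$ instead of $K$. By
Lemma~\ref{Lunit} we have $\dim\nu\cE\ge m+d$.

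We first decompose $\cE$. Put $H_0=F/\Phi(R)$ and $A_0=R/\Phi(R)$.
Lemma~\ref{Lemb} gives a set $T$ of admissible primes and a homomorphism
$\Gal(L_T/K_1)\to H_0$ over $\Gamma$; it is onto because
$A_0\subseteq\Phi(H_0)$. After enlarging $T$ we may assume that $f_T$ is
injective. The induced map $\beta:C_T\to A_0$ sends $u_T$ to the class of
$H_0$. A lift $F\to\Gal(L_T/K_1)$ of $F\to H_0$ maps $R$ into $C_T$, hence
it factors through $H_0$. This splits $\beta$, and
$C_T=A_0\oplus\ker\beta$.

Let $P\to A_0$ be a projective cover, with kernel $Z\subseteq IP$; the
module $P$ is free. By the uniqueness of projective covers we can write
$\Lambda^T=P\oplus P'$ in such a way that $\Lambda^T\to C_T$ is the sum of
this cover and a map $P'\to\ker\beta$. Hence $f_T(\cE)=Z\oplus Z'$ with
$Z'\subseteq P'$. As $\nu Z=0$, the module $Z'$ maps onto $\Lambda^{m+d}$,
and by injectivity this map extends to $\theta:P'\to\Lambda^{m+d}$.

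Next we construct $K'$. Choose $\widetilde\rho_i\in P$ above the classes
of the $\rho_i$ in $A_0$, and a map $\eta:\Lambda^{m+d}\to P\oplus\Lambda$
with image $(\sum\Lambda\widetilde\rho_i)\oplus I$. Define
$$\phi:P\oplus P'\lra P\oplus\Lambda,\qquad
\phi(y,y')=(y,0)+\eta\theta(y').$$
The image of $\phi f_T$ is $(Z+\sum\Lambda\widetilde\rho_i)\oplus I$, so
its cokernel is $A\oplus\F_2$. The map $C_T\to A\oplus\F_2$ induced by
$\phi$ is $\beta$ followed by $A_0\to A\oplus0$. If $e_1,e_2,\ldots$ is a
basis of $P$, we give $P\oplus\Lambda$ the basis
$(0,1),(e_1,1),(e_2,1),\ldots$, and write $\phi f_T=f_S$ with respect to
it, where $S\cap T=\emptyset$. Lemma~\ref{Lray} shows that
$$\Gal(L_S/K_1)\simeq H\times\Z/2$$
as extensions of $\Gamma$ by $A\oplus\F_2$. By our choice of basis, all
inertia groups above $S$ map isomorphically onto the second factor, and
one of them is equal to it. Let $K'$ be the fixed field of $H$. Then
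$(K':K)=4$, and $L_S/K'$ is unramified with Galois group $H$.

It remains to find the kernel of $G=G(K')\to H$. The inverse image of $A$
is $N=\Gal({K'}^\infty/LK')$. The group $\widetilde N=\Gal({K'}^\infty/L)$
is generated by inertia groups of order $2$ above $S$, hence
$\widetilde N^\ab=\Gal(L_S/L)=A\oplus\F_2$. Let $\iota$ generate an inertia
group which maps onto $0\oplus\F_2$. Then
$\widetilde N=N\rtimes\la\iota\ra$, so the kernel of $N^\ab\to A$ is
$J=(\iota-1)N^\ab$. We have to show that $J=0$.

The involution $\iota$ acts on $H^*=G/[N,N]$ by conjugation, and it acts
trivially on $H^*/J=H$. So $\delta(h)=\iota(h)h^{-1}$ defines a crossed
homomorphism $H^*\to J$, and therefore a homomorphism
$\overline\delta:H^*\to J/(2J+[J,H^*])$. Since
$\delta(J)=(\iota-1)^2N^\ab=2J$, the map $\overline\delta$ factors through
$H$. It then kills $A$, because $A\subseteq\Phi(H)$. But $\delta(N^\ab)=J$,
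so $J=2J+[J,H^*]$. As $H^*$ is a finite $2$-group, this implies $J=0$.
\end{proof}

\section{A Family of $2$-Groups}\label{S4}

\subsection{Modules with Few Relations}

Let $\Gamma$ be a finite metacyclic $2$-group with an epimorphism onto
$(\Z/s)^2=\la\sigma,\tau\ra$, where $s\ge 4$. Then $d(\Gamma)=2$ and
$r(\Gamma)\le3$. For $1\le j\le s$ we let $\Gamma$ act on
$W_j=\F_2[v]/(v^j)$ by
\begin{equation}\label{Eact}
\sigma=1+v,\qquad \tau=1+v^3.
\end{equation}
The purpose of the second operator is to bound the number of relations of
$W_j\rtimes\Gamma$ independently of $j$; this device goes back to
Baumslag \cite{Bau}.

\begin{lem}\label{Lmod}
Let $a\ge1$.
\begin{enumerate}
\item[i)] We have $\dim H_1(\Gamma,X)\le\dim X_\Gamma+\dim X^\Gamma$ for
every finite $\F_2[\Gamma]$-module $X$.
\item[ii)] The invariants and the coinvariants of $W_j\otimes W_j$ have
dimension at most $4$. If $2i\ge\min(j,4)$, then every $\Gamma$-invariant
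bilinear form on $W_j^a$ vanishes on $v^iW_j^a\times v^iW_j^a$.
\item[iii)] We have $d(W_j^a\rtimes\Gamma)=a+2$ and
$r(W_j^a\rtimes\Gamma)\le4a^2+3a+3$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Let $C$ be a cyclic normal subgroup with cyclic quotient $Q$. Then
$H_1(Q,X_C)$ is a quotient of $(X_C)^Q$, and $H_1(C,X)_Q$ is a quotient of
$(X^C)_Q$. For a cyclic group, invariants and coinvariants have the same
dimension. Now use the Hochschild--Serre spectral sequence.

ii) The coinvariants are the quotient of
$W_j\otimes W_j=\F_2[x,y]/(x^j,y^j)$ by the ideal $\fa$ generated by
$x+y+xy$ and $x^3+y^3+x^3y^3$. The first relation gives $y=x/(1+x)$, and
the second then becomes $x^4$ times a unit. So the quotient is
$\F_2[x]/(x^j,x^4)$, in which $x^iy^i=0$ for $2i\ge\min(j,4)$. The
invariants form the annihilator of $\fa$. Its dimension is the codimension
of $\fa$, since $\F_2[x,y]/(x^j,y^j)$ is a Frobenius algebra.

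iii) For $X=W_j^a$ we have $\dim X_\Gamma=\dim X^\Gamma=a$, and
$H_2(X,\F_2)$ is an extension of $X$ by $\ext^2X$. The spectral sequence
bounds the relation rank by
$$r(\Gamma)+\dim H_1(\Gamma,X)+\dim H_2(X,\F_2)_\Gamma\le3+2a+(a+4a^2).$$
The value of the generator rank is clear.
\end{proof}

\subsection{The Group $\Theta_s$}

Put $V=\F_2^2$ and $W=W_s$, and consider the graded algebra
$$B=\bigoplus_{m=0}^sB_m,\qquad B_m=V^{\otimes m}\otimes\ext^mW,$$
with the multiplication of the tensor algebra on the first factor and that
of the exterior algebra on the second. It is generated by $B_1$ and defined
by the quadratic relations $(a\otimes w)(a'\otimes w)=0$, where $a,a'\in V$
and $w\in W$. Let $E_{ij}$ be the $5\times5$ matrix units, and put
$$M=\bigoplus_{i\ne j}B_1E_{ij}\simeq W^{40}.$$
Let $D\subseteq\Mat_5(B_2)$ be the span of the commutators $xy+yx$ with
$x,y\in M$. We define $\Theta_s$ to be the group of units of
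$\Mat_5(B/B_{\ge3})$ generated by the elements $1+bE_{ij}$ with $b\in B_1$
and $i\ne j$. Each map $b\mapsto1+bE_{ij}$ is a homomorphism, so taking
the part of degree one identifies $\Theta_s^\ab$ with $M$. If two elements
have parts $x$ and $y$ in degree one, their commutator is $1+xy+yx$. Thus
we have a central extension
$$1\lra D\lra\Theta_s\lra M\lra1$$
in which $D$ is the commutator subgroup. The group $\Gamma$ acts on it
through $W$.

The proof of the next result is a Lie algebra version of a familiar
computation with Steinberg relations; compare Krsti\'c and McCool
\cite{KM}.

\begin{prop}\label{Pfin}
Every pro-$2$ group $N$ with $N/\gamma_3(N)\simeq\Theta_s$ is finite.
\end{prop}

\begin{proof}
Let $\fL=\bigoplus\fL_m$ be the Lie algebra over $\F_2$ generated by
$\fL_1=M$, with the kernel of $\ext^2M\to D$ as its defining relations;
thus $\fL_2=D$. The Lie algebra $\bigoplus\gamma_m(N)/\gamma_{m+1}(N)$ is a
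quotient of $\fL$, so it suffices to show that $\fL$ has finite dimension.

We construct linear maps $x_{ij}:B_m\to\fL_m$, for $m\ge1$ and $i\ne j$,
such that
\begin{align}
[x_{ij}(a),x_{kl}(b)]&=0 &&\text{if } j\ne k,\ l\ne i,\label{E1}\\
[x_{ij}(a),x_{jl}(b)]&=x_{il}(ab)&&\text{if } i,j,l
\text{ are distinct},\label{E2}
\end{align}
for homogeneous $a,b$ of positive degree. For $m\le2$ we take
$x_{ij}(b)=bE_{ij}$. Let $m\ge3$, and assume that the maps are defined,
and the relations hold, in degrees less than $m$. If $a,b,c$ have positive
degrees with sum $m$, and $i,j,k,l$ are distinct, then the Jacobi identity
gives
\begin{equation}\label{E3}
[x_{ij}(a),x_{jl}(bc)]=[x_{ij}(a),[x_{jk}(b),x_{kl}(c)]]
=[x_{ik}(ab),x_{kl}(c)].
\end{equation}
Fix $i\ne l$ and $a_1,\ldots,a_m\in B_1$. For $j\notin\{i,l\}$ and
$1\le p<m$ put
$$y(j,p)=[x_{ij}(a_1\cdots a_p),x_{jl}(a_{p+1}\cdots a_m)].$$
By \eqref{E3} we have $y(j,p)=y(k,q)$ whenever $j\ne k$ and $p\ne q$. There
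are three values of $j$ and at least two values of $p$, so all $y(j,p)$
coincide. Their common value defines a linear map
$B_1^{\otimes m}\to\fL_m$. It kills the relations of $B$ in the positions
$q,q+1$, as we see by taking $p\ne q$. Hence it induces a map $x_{il}$ on
$B_m$, and \eqref{E2} holds in degree $m$. In \eqref{E1} we may assume, by
symmetry and linearity, that $b=b'b''$ with factors of positive degree.
Choose an index $h\notin\{i,j,k,l\}$. Then
$x_{kl}(b)=[x_{kh}(b'),x_{hl}(b'')]$, and both entries commute with
$x_{ij}(a)$. This completes the induction.

Let $X$ be the span of all $x_{ij}(a)$, and let $Y$ be the span of all
$$h_{ij}(a,b)=[x_{ij}(a),x_{ji}(b)]=h_{ji}(b,a).$$
Both spaces have finite dimension, and $[X,X]\subseteq X+Y$. We claim that
$[h_{ij}(a,b),x_{kl}(c)]\in X$. If $\{k,l\}\ne\{i,j\}$, this follows from
the Jacobi identity together with \eqref{E1} and \eqref{E2}. The other
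case reduces to this one, since $h_{ij}(a,b)$ can be expressed through
other pairs of indices. Indeed, let $i,j,p,q$ be distinct. For $a,b\in B_1$
we have the identity
$$h_{ij}(a,b)=h_{iq}(a,b)+h_{pj}(a,b)+h_{pq}(a,b)$$
in $D$, where $h_{ij}(a,b)=abE_{ii}+baE_{jj}$. In higher degrees the
Jacobi identity gives
$$h_{ij}(a'a'',b)=h_{ip}(a',a''b)+h_{jp}(ba',a'').$$
Thus $X+Y$ contains $M$ and is stable under brackets with $M$, and so
$\fL=X+Y$.
\end{proof}

\begin{prop}\label{Psec}
Let $\Pi$ be a finite $2$-group and let $C>0$. If $s$ is large enough in
terms of $\Pi$ and $C$, then $\Pi$ is a section of every finite $2$-group
$U$ which has a quotient $\Theta_s$ and satisfies $d(U)\le Cs$ and
$r(U)\le Cs^2$.
\end{prop}

\begin{proof}
Suppose that $\Pi$ is generated by $k\ge1$ elements. Choose $c\ge3$ such
that the $(c+1)$-th power of the augmentation ideal of $\F_2[\Pi]$ is zero.
Choose $e$ with $2^e\ge kc$, and put $m=ec$.

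Take a minimal presentation of $U$ on generators $u_1,\ldots,u_d$, with
$r$ relations. The Magnus map $u_j\mapsto1+X_j$ gives
$$\F_2[U]=\F_2\la\!\la X_1,\ldots,X_d\ra\!\ra/J,$$
where the closed ideal $J$ is generated by power series $f_1,\ldots,f_r$
without terms of degree less than $2$ (see \cite[Ch.~7]{Koch}). Let $x_j$
be the image of $u_j$ in $M$; these elements span $M$. Define a
homomorphism of graded algebras
$$\psi:\F_2\la X_1,\ldots,X_d\ra\lra\Mat_5(B),\qquad X_j\mapsto x_j.$$
Since the relations of $U$ hold in $\Theta_s$, the map $\psi$ kills the
quadratic part of each $f_i$.

Let $J_m$ consist of the parts of degree $m$ of those elements of $J$
which have no terms of lower degree. Modulo terms of degree greater than
$m$, an element of $J$ is a sum of products $wf_iw'$, where $w,w'$ are
monomials of total degree at most $m-2$. If the total degree is $m-2$,
then $\psi$ kills the part of degree $m$ of $wf_iw'$. Counting the other
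products, we find
$$\dim\psi(J_m)\le rm^2d^{m-3}\le m^2C^{m-2}s^{m-1}<\binom sm$$
for large $s$. Now $\Mat_5(B_m)$ is the direct sum of the $\binom sm$
spaces $\Mat_5(V^{\otimes m}\otimes\omega)$, where $\omega$ runs through
the products of $m$ distinct elements of a basis of $W$. We can therefore
fix $\omega$ with
\begin{equation}\label{E4}
\psi(J_m)\cap\Mat_5(V^{\otimes m}\otimes\omega)=0.
\end{equation}

Write $\omega=\omega_1\cdots\omega_c$ with monomials $\omega_j$ of degree
$e$. Choose distinct words $a_{ij}\in V^{\otimes e}$ in a basis of $V$, for
$1\le i\le k$ and $1\le j\le c$, and put
$b_i=\sum_ja_{ij}\otimes\omega_j\in B_e$. The $\omega_j$ commute and have
square zero, so
\begin{equation}\label{E5}
b_{i_1}\cdots b_{i_c}=\Big(\sum_{\pi\in S_c}a_{i_1,\pi(1)}\cdots
a_{i_c,\pi(c)}\Big)\otimes\omega .
\end{equation}
No word occurs twice in these $k^c$ sums, hence the elements \eqref{E5}
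are linearly independent.

The matrix $b_i(E_{12}+E_{21})$ is a sum of Lie brackets of length $e$ in
elements of $M$, and hence in the $x_j$. The corresponding product $g_i$
of group commutators in the $u_j$ has a Magnus expansion $1+Y_i+\cdots$,
where $Y_i$ is homogeneous of degree $e$, the omitted terms have higher
degree, and $\psi(Y_i)=b_i(E_{12}+E_{21})$.

Map the free group on $k$ generators to $U$ by sending the generators to
the $g_i$, and let $z$ lie in the kernel. Suppose that the lowest term in
the Magnus expansion of $z-1$ is a form $q\ne0$ of degree $c'\le c$. Then
$q(Y_1,\ldots,Y_k)Y_1^{c-c'}$ lies in $J_m$. By \eqref{E5}, its image under
$\psi$ is a nonzero element of $\Mat_5(V^{\otimes m}\otimes\omega)$, which
contradicts \eqref{E4}. So $z-1$ lies in the $(c+1)$-th power of the
augmentation ideal, and $z$ has trivial image in $\Pi$. Thus $\Pi$ is a
quotient of the subgroup $\la g_1,\ldots,g_k\ra$ of $U$.
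\end{proof}

\section{The $2$-class field tower of $K$}\label{S5}

We now prove Theorem~\ref{main}. Fix $n\ge21$, and let $s\ge4$ be a power
of $2$. We shall use repeatedly that a subgroup of a finite tower group is
the tower group of its fixed field. Table~\ref{T1} lists the fields that
will be constructed; each of them contains the previous one.

\begin{table}[h]
\caption{}\label{T1}
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|} \hline
field & degree & tower group & obtained from \\ \hline\hline
$k$ & $4$ & metacyclic & Proposition \ref{Pseed} \\ \hline
$k_1$ & $2^{n-17}$ & $\Delta$ & a subgroup \\ \hline
$k_2$ & $2^{n-12}$ & $W_1^5\times\Delta$ & Lemma \ref{Lstab} \\ \hline
$k_3$ & $2^{n-10}$ & $W_2^5\rtimes\Delta$ & Proposition \ref{Plift} \\ \hline
$k_4$ & $2^{n-8}$ & $W_{8s}^5\rtimes\Delta$ & Proposition \ref{Plift} \\ \hline
$k_5$ & $2^{n-2}$ & $M\rtimes\Gamma$ & a subgroup \\ \hline
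$K$ & $2^n$ & $G$ & Proposition \ref{Plift} \\ \hline
\end{tabular}
\end{center}
\end{table}

\subsection{The Fields $k_1,\ldots,k_5$}

Take $k$ as in Proposition~\ref{Pseed}, with $t=2^ns$. The inverse image
of a subgroup of index $2^{n-19}$ of $(\Z/t)^2$ is a metacyclic group
$\Delta$ with a quotient $(\Z/8s)^2=\la\sigma,\tau\ra$. Its fixed field
$k_1$ has degree $2^{n-17}\ge16$. We let $\Delta$ act on $W_j$, for
$j\le8s$, by \eqref{Eact}.

The group $\Delta\times(\Z/2)^i$ has $d=i+2$ and
$r\le3+2i+\frac12i(i+1)$, so that
$$2(r+2d)\le i^2+9i+14\le16\cdot2^i.$$
Hence Lemma~\ref{Lstab} can be applied five times. It yields a field $k_2$
of degree $2^{n-12}\ge512$ with $G(k_2)\simeq W_1^5\times\Delta$.

Put $H_j=W_j^5\rtimes\Delta$. By Lemma~\ref{Lmod} we have $d(H_j)=7$ and
$r(H_j)\le118$. Let $(i,j)$ be $(1,2)$ or $(2,8s)$, and suppose that $H_i$
is the tower group of a totally complex field of degree at least $512$. We
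apply Proposition~\ref{Plift}, taking for the $\rho$'s the relations in a
minimal presentation of $H_j$. This is allowed because
$2(118+14+118)=500$. Here $H=H_j$ and $A=v^iW_j^5$, and we obtain an
extension of degree $4$ whose tower group maps onto $H_j$.

This map is an isomorphism. Otherwise, by the description of its kernel,
it would factor through a central extension of $H_j$ by $\Z/2$ in which
the inverse image of $A$ is not abelian. Commutators in this extension
would define a $\Delta$-invariant bilinear form on $W_j^5$ which does not
vanish on $A\times A$, contrary to Lemma~\ref{Lmod}.ii). The two choices
of $(i,j)$ thus give the fields $k_3$ and $k_4$.

Let $\Gamma\subset\Delta$ be the inverse image of
$\la\sigma^8,\tau^8\ra\simeq(\Z/s)^2$. It is metacyclic and has index $64$.
The module $W_{8s}$ is free of rank $8$ over $\F_2[v^8]/(v^{8s})$, and
$\sigma^8$ and $\tau^8$ act as $1+v^8$ and $1+(v^8)^3$. As a
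$\Gamma$-module, $W_{8s}^5$ is therefore isomorphic to $W_s^{40}\simeq M$,
where $\Gamma$ acts on $W_s$ as in Section~\ref{S4}. We let $k_5$ be the
fixed field of $M\rtimes\Gamma\subset G(k_4)$.

\subsection{Construction of $K$}

By Lemma~\ref{Lmod}, the group $G(k_5)=M\rtimes\Gamma$ has $d=42$ and
$r\le6523$. Since $D$ is the commutator subgroup of $\Theta_s$, there is an
epimorphism $F\to\Theta_s\rtimes\Gamma$ from the free pro-$2$ group of rank
$42$. Let $R\subset F_0$ be the inverse images of $D\subset\Theta_s$, so
that $F/R=G(k_5)$ and $F/F_0=\Gamma$. We have an exact sequence of finite
$\F_2[\Gamma]$-modules
$$0\lra Y_0\lra Y=R/\Phi(R)[R,F_0]\lra D\lra0,$$
and $\dim Y_\Gamma=r\le6523$. The module $D$ is a quotient of
$M\otimes M\simeq(W\otimes W)^{1600}$. It is also a submodule of
$\Mat_5(B_2)\simeq(\ext^2W)^{100}$, which embeds into
$(W\otimes W)^{100}$. Lemma~\ref{Lmod} now gives
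$$\dim(Y_0)_\Gamma\le\dim Y_\Gamma+\dim H_1(\Gamma,D)
\le6523+6400+400=13323.$$
Hence $Y_0$ is generated as a module by the classes of elements
$\rho_1,\ldots,\rho_m\in R$ with $m\le13323$. As
$2(6523+84+13323)<2^{19}\le(k_5:\Q)$, we can apply Proposition~\ref{Plift}
to $k_5$ and these elements. Let $K$ be the resulting field. It is totally
complex of degree $2^n$, and we put $G=G(K)$.

\subsection{Proof that the Tower is Finite}

Let $H$ and $A$ be as in Proposition~\ref{Plift}. By the choice of the
$\rho_i$, the quotient of $H$ by the image of $[R,F_0]$ is
$\Theta_s\rtimes\Gamma$. Let $N$ be the kernel of $G\to\Gamma$, and let
$N_1\subset N$ be the inverse image of $A$. The kernel $[N_1,N_1]$ of
$G\to H$ lies in $[N_1,N]$. Consequently
$$G/[N_1,N]\simeq\Theta_s\rtimes\Gamma,\qquad N/[N_1,N]\simeq\Theta_s,$$
and in particular $\rank\Cl_2(K)=d(G)=42$. The image of $N_1$ in
$\Theta_s$ is the commutator subgroup $D$, so $N_1=\gamma_2(N)$ and
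$[N_1,N]=\gamma_3(N)$. By Proposition~\ref{Pfin} the group $N$ is finite,
and hence so is $G$.

\subsection{Proof that $\Pi$ is a Section of $G$}

Since $G$ is finite, Lemma~\ref{Lunit} gives $r(G)\le C$ with
$C=42+2^{n-1}$, a number which does not depend on $s$. Let $\Gamma_0$ be
the kernel of $\Gamma\to(\Z/s)^2$, and let $U$ be its inverse image in $G$.
The group $\Gamma_0$ acts trivially on $\Theta_s$, so $U$ maps onto
$\Theta_s\times\Gamma_0$, and hence onto $\Theta_s$. As $\Gamma_0$ is
metacyclic, we have $d(U)\le d(N)+2=40s+2\le Cs$. As $(G:U)=s^2$, the
Reidemeister--Schreier theorem gives $r(U)\le s^2r(G)\le Cs^2$.

Proposition~\ref{Psec} now shows that $\Pi$ is a section of $G$ for all
sufficiently large $s$, and by Galois theory this is assertion ii). We
obtain infinitely many fields, because $\#G\ge2^{40s}$. Finally, the
length of the tower of $K$ is at least the derived length of $\Pi$, which
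can be as large as we please. This completes the proof of
Theorem~\ref{main}.

\end{document}
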